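# Doubly Periodic Monopoles and ALH\* Gravitational Instantons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every ALH\* gravitational instanton is a moduli space of smooth doubly periodic monopoles with its $L^2$ metric. This is the ALH\* case of the modularity conjecture. We also prove that such moduli spaces are complete in every rank, provided that they contain no reducible monopole.

## 1 Introduction

Mochizuki [M3] described monopoles on a flat 3-torus by algebraic data on an elliptic curve. After a direction is chosen, a monopole becomes a mini-holomorphic bundle, and the scattering map reduces it to vector bundles on the curve. The monopole is recovered by solving the Hermitian–Einstein equation on the product with a circle. We apply this method on $\mathbb R\times T^2$, letting the direction vary, to a problem in Riemannian geometry: the realization of gravitational instantons as moduli spaces.

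### 1.1 Doubly periodic monopoles

#### 1.1.1 Asymptotic data

Let $\Gamma$ be a lattice of rank 2 in the oriented Euclidean space $\mathbb R^3$. Let $t$ be a linear function of norm one which vanishes on $\Gamma$. We set $Y:=\mathbb R^3/\Gamma=\mathbb R_t\times T$, and write $|T|$ for the area of $T$. A *monopole* $\mathbb A=(E,h,\nabla,\phi)$ on $Y$ consists of a Hermitian bundle, a unitary connection and a skew-adjoint endomorphism with $F(\nabla)=*\nabla\phi$. It is *reducible* if it is a non-trivial direct sum.

We call a monopole *elementary* if $\phi$ is scalar and $\nabla$ is pulled back from an irreducible connection on $T$ with constant scalar curvature form. Its rank $r$ and degree $d$ are then coprime, and
$$i\phi=2\pi\mu t/|T|+m,\qquad \mu=d/r,\quad m\in\mathbb R .$$
A *type* is a pair of monopoles
$$\mathbb F_\pm=\bigoplus_{j\in J_\pm}F_j^{\oplus k_j}$$
of equal rank with isomorphic determinants. Here the $F_j$ are elementary, of slope $\mu_j$, and pairwise non-isomorphic within each of $J_+$ and $J_-$.

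#### 1.1.2 Moduli spaces

Fix a small $\delta>0$ as in Section 2.3. Let $M=M(\mathbb F_+,\mathbb F_-)$ be the set of isomorphism classes of monopoles asymptotic to $\mathbb F_\pm$ as $t\to\pm\infty$. This means that, for some unitary identification on each end, the differences of the connections and of the Higgs fields lie in $e^{-\delta|t|}L^2$, together with all their derivatives. The identification is not part of the data.

**Theorem 1.1.** *Suppose that $M$ contains no reducible monopole. Then the $L^2$ metric of $M$ is a complete hyperkähler metric. In the complex structure attached to any direction parallel to a vector of $\Gamma$, there is a proper holomorphic map $M\to\mathbb C^N$ with Poisson commuting components.*

### 1.2 ALH\* gravitational instantons

A *gravitational instanton* is a complete non-compact hyperkähler 4-manifold with square integrable curvature. The non-flat ones fall into the types ALE, ALF, ALG, ALG\*, ALH and ALH\* [SZ]. Those of type ALH\* have volume growth $r^{4/3}$ and form ten deformation families [CJL]. They include the Tian–Yau metrics on complements of anticanonical elliptic curves in del Pezzo surfaces [TY], and Hein's metrics on complements of $I_b$ fibres in rational elliptic surfaces [He].

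**Theorem 1.2.** *Let $X$ be any ALH\* gravitational instanton. There exist a lattice $\Gamma$ and a type $(\mathbb F_+,\mathbb F_-)$ of rank at most $12$ such that $M(\mathbb F_+,\mathbb F_-)$ contains no reducible monopole and, with its $L^2$ metric, is isomorphic to $X$ as a hyperkähler manifold.*

The ranks and degrees of the $F_j$ are those of an exceptional collection on a del Pezzo surface, listed in Section 5.1. The remaining parameters are, up to a common real factor, linear in the periods of $X$. For example, the Tian–Yau metric on the complement of a smooth plane cubic is a moduli space of $U(2)$ monopoles.

### 1.3 Earlier work

The modularity conjecture, attributed to Boalch [Bo], asserts that every gravitational instanton is a gauge-theoretic moduli space. For the types ALE and ALF see [Kr, CK]. Fredrickson, Mazzeo, Swoboda and Weiss [FMSW] settled one ALG case, and Cao [Ca1, Ca2] treated further ALG and ALG\* types. These three papers use Hitchin moduli spaces. The type ALH without a star is not considered here.

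Cherkis and Ward [CW] initiated the study of the moduli spaces of doubly periodic monopoles, or *monowalls*. They predicted that the four-dimensional ones have less than quadratic volume growth, and Cherkis [Ch] proposed them as the source of such gravitational instantons. Approximate metrics were computed in [HKM, MW]. We know of no earlier proof of completeness, nor of an identification of one of these metrics with a gravitational instanton.

Several of our tools have precedents.

- Section 2.3 is a standard construction; compare Foscolo [Fo]. We understand that T. Harris has also studied it for monowalls, in work that we have not been able to consult.
- The passage from stable bundles to monopoles through Simpson's theorem [Si] goes back to Charbonneau and Hurtubise [CH]. Proposition 3.1 is a variant of Mochizuki's correspondence for doubly periodic monopoles [M2]. We prove the form that we need, with decay rates and dependence on parameters.
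- Bundles with two filtrations on an elliptic curve occur in the Riemann–Hilbert correspondence for $q$-difference equations, in the work of Ramis, Sauloy and Zhang [RSZ] and of Kontsevich and Soibelman.
- Affine del Pezzo surfaces appear as related moduli spaces in [JR, Chi], and symplectic structures on spaces of complexes appear in [HP]. The collections of Section 5.1 are modelled on those of Karpov and Nogin [KN].

### 1.4 Outline

For a generic direction $v$, Section 3 identifies $M$ with a space of bundles with two filtrations on an elliptic curve $\Sigma_v$. Section 4 deduces Theorem 1.1, and shows that four-dimensional moduli spaces with finite Betti numbers and $b_1=0$ have square integrable curvature. Section 5 identifies the space of bundles with $S_v\setminus\Sigma_v$ for a del Pezzo surface $S_v$. In Section 6 we vary $v$ to obtain all the periods of $M$, and apply the Torelli theorem of [CJL].

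## 2 Preliminary

We set $\nabla_0:=\phi$, so that a monopole is an $S^1$-invariant instanton on $S^1\times Y$. The Laplacian $\Delta$ is the sum of the second derivatives. For a function $f$ on $Y$, we write $\bar f(t)$ for its mean on $\{t\}\times T$. If $f$ is subharmonic, then $\bar f$ is convex. If $f$ is also bounded above on $\{t\ge0\}$, its supremum there is attained on $\{t=0\}$. A bounded subharmonic function on $Y$ is constant.

### 2.1 Mini-holomorphic bundles

Let $(v,v',v'')$ be an oriented orthonormal basis, and set $u=u_v:=\langle\cdot,v'\rangle+i\langle\cdot,v''\rangle$. For a monopole, the operators
$$\partial_{E,v}=\nabla_v-i\phi,\qquad \partial_{E,\bar u}=\nabla_{\bar u}$$
commute. They form its *mini-holomorphic structure* $\bar\partial_E$ [M3]. The remaining part of the Bogomolny equation is the Hermitian–Einstein equation $\Lambda F=0$ on $S^1\times Y$. Hence a section $\psi$ with $\bar\partial_E\psi=0$ satisfies $\Delta|\psi|^2=2\sum_{\alpha=0}^3|\nabla_\alpha\psi|^2$, and $\log|\psi|$ is subharmonic.

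Suppose that $t(v)>0$. Then $u$ maps $Y$ onto the elliptic curve $\Sigma_v:=\mathbb C/u(\Gamma)$, and the fibres are lines. The sections killed by $\partial_{E,v}$, which we call *constant*, form a holomorphic bundle $V$ on $\Sigma_v$, and $E$ is its pull-back. A constant section $\sigma$ of an elementary monopole satisfies
$$\log|\sigma|=\kappa\mu t^2+\frac{m}{t(v)}\,t+\text{const},\qquad \kappa:=\frac{\pi}{|T|\,t(v)},\tag{2.1}$$
along each line.

The *Abel sum* of the line bundle $\mathcal O(\sum n_ip_i)$ on $\Sigma_v$ is $\sum n_ip_i\in\Sigma_v$. The next lemma says that these sums are the projections of one point of $Y$. It plays the role that the vector-valued degree of Kontsevich and Soibelman plays in [M3, Section 4].

**Lemma 2.1.** *The elementary monopoles of rank one form a group isomorphic to $\mathbb Z\times Y$. The isomorphism can be chosen so that, for every $v$ with $t(v)>0$, the line bundle attached to $(d,\xi)$ has degree $d$ and Abel sum $u(\xi)$.*

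*Proof.* Let $e$ be the unit vector dual to $t$. In degree zero, write $\nabla=d+i\theta$ and $i\phi=m$, with $\theta$ constant and orthogonal to $e$. A multivalued mini-holomorphic section is $e^{\ell}$, where $\ell=m\langle v,\cdot\rangle-i\theta$. By Legendre's relation, the Abel sum is $\pm(2\pi i)^{-1}(\ell\wedge u)(\gamma_1,\gamma_2)$ for an oriented basis $\gamma_1,\gamma_2$ of $\Gamma$, with a universal sign. Since $v\times u=-iu$, this equals $u(\xi)$ for
$$\xi=\mp\frac{|T|}{2\pi}(me+e\times\theta).$$
This formula identifies the monopoles of degree zero with $Y$.

In degree one, choose a monopole invariant under $(x,\phi)\mapsto(-x,-\phi)$. Its Abel sum is a 2-torsion point $u(\gamma/2)$, and $\gamma\in\Gamma/2\Gamma$ is independent of $v$ by continuity. We assign $(1,\gamma/2)$ to it. ∎

By [At], an elementary monopole is determined by its rank $r$ and its determinant $(d,\xi)$, and every triple with $\gcd(r,d)=1$ occurs. Its bundle on $\Sigma_v$ is stable, because it carries an irreducible projectively flat unitary connection. We write $(r_j,d_j,\xi_j)$ for the data of $F_j$, and we also write $F_j$ for its bundle.

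### 2.2 Bifiltered bundles

Let $\Xi\subset\mathbb R^3$ be the countable group generated by $\Gamma$ and lifts of the $\xi_j$. We call $v$ *generic* if $t(v)>0$ and $u_v$ is injective on $\Xi$. Only countably many $v$ with $t(v)>0$ are excluded. For generic $v$, the bundles $F_j$ are pairwise non-isomorphic within each $J_\pm$. In particular, two of them with the same slope have no extensions.

**Definition 2.2.** A *bifiltered bundle* of type $(\mathbb F_+,\mathbb F_-)$ is a holomorphic bundle $V$ on $\Sigma_v$ with two increasing filtrations $V^\pm_\mu$ by subbundles such that
$$\operatorname{Gr}^\pm_\mu V\simeq\bigoplus_{j\in J_\pm,\ \mu_j=\mu}F_j^{\oplus k_j}.$$
A *subobject* is a subbundle $V'$ such that each induced subsheaf $\operatorname{Gr}^\pm_\mu V'\subset\operatorname{Gr}^\pm_\mu V$ is a direct summand. We call $V$ *irreducible* if its only subobjects are $0$ and $V$.

A subobject is bifiltered with multiplicities $k'_j\le k_j$, and its quotient has multiplicities $k_j-k'_j$. For generic $v$, these multiplicities again define types. Indeed, the two determinants give the same line bundle, so they are isomorphic by Lemma 2.1.

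Smooth splittings of the two filtrations give a *presentation* $P=(\tau,\beta_+,\beta_-)$ of $V$. Here $\beta_\pm\in\Omega^{0,1}(\Sigma_v,\operatorname{End}\mathbb F_\pm)$ strictly lower the slope, and $\tau\colon\mathbb F_+\to\mathbb F_-$ is a smooth isomorphism which intertwines $\bar\partial+\beta_+$ and $\bar\partial+\beta_-$. By (2.1), the pull-back of $\beta_\pm$ to $Y$ is $O(e^{-ct^2})$ with all derivatives, for some $c>0$.

### 2.3 The hyperkähler structure

Write $d\eta=(\nabla_\alpha\eta)_{\alpha=0}^3$ for an endomorphism $\eta$, and set $L:=d^*d$. For $\mathbb F_\pm$ we have $L=-\partial_t^2+L_t$, where $L_t=\nabla_T^*\nabla_T+|\operatorname{ad}\phi|^2$. For large $|t|$, the skew-adjoint kernel of $L_t$ is $\mathfrak k_\pm:=\bigoplus_{J_\pm}\mathfrak u(k_j)$, and $L_t\ge\delta_0^2$ on its complement for some $\delta_0>0$. We fix $0<\delta<\delta_0$.

Let $H^l_\delta$ be the space of skew-adjoint endomorphisms whose derivatives $\nabla_{\alpha_1}\cdots\nabla_{\alpha_p}$, for $p\le l$, lie in $e^{-\delta|t|}L^2$. These are Sobolev spaces for a connection of bounded geometry on $S^1\times Y$. Fix $l\ge3$ and cut-off functions $\chi_\pm$ for the two ends. The Lie algebra of the gauge group is
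$$\mathfrak g:=H^{l+1}_\delta\oplus\chi_+\mathfrak k_+\oplus\chi_-\mathfrak k_- .$$

**Lemma 2.3.** *For $\mathbb A\in M$, the kernel of $L\colon\mathfrak g\to H^{l-1}_\delta$ is the space of parallel endomorphisms, and the image is its annihilator.*

*Proof.* First replace $\mathbb A$ by a pair $(\nabla,\phi)$ that equals $\mathbb F_\pm$ on the ends. The inequalities of Kato and Hardy and Rellich's theorem give $\|e^{-\delta|t|}\eta\|_{L^2}\le C\|d\eta\|_{L^2}$ on a complement of the parallel sections. So if $\zeta\in H^{l-1}_\delta$ annihilates the parallel sections, then $L\eta=\zeta$ has a solution with $d\eta\in L^2$.

On each end, the $\mathfrak k_\pm$-component of $\eta$ solves $-\eta''=\zeta$ with $\eta'\in L^2$. It therefore tends to a limit at the rate $\delta$. The complementary component lies in $L^2$, because $L_t\ge\delta_0^2$. Pairing the equation with this component times a truncation of $e^{2\delta|t|}$ shows that it lies in $e^{-\delta|t|}L^2$. Interior estimates give $\eta\in\mathfrak g$, so $L$ has index zero.

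Passing to $\mathbb A$ changes $L$ by a compact operator. Integration by parts then identifies the kernel and the image. ∎

Deformations of $\mathbb A$ are elements $a=(a_0,\dots,a_3)$ of $H^l_\delta\otimes\mathbb H$, with norm $-\int\sum\operatorname{tr}a_\alpha^2$. Left multiplication gives complex structures $I_v$ and Kähler forms $\omega_v$, linear in $v\in\mathbb R^3$. We set $\Omega_v:=\omega_{v'}+i\omega_{v''}$. The structure $I_v$ is the one for which the variation of $\bar\partial_E$ is complex linear. Regarding $a$ as that variation, we have
$$\Omega_v(a,a')=-\int_Y\operatorname{tr}(a\wedge a')\wedge du.\tag{2.2}$$

The gauge condition and the linearized equation form the operator $\mathsf D=(d^*,d^*I_1,d^*I_2,d^*I_3)$, and $\mathsf D\mathsf D^*=L\otimes1$. If $\mathbb A$ is irreducible, Lemma 2.3 gives an $L^2$-orthogonal decomposition
$$H^l_\delta\otimes\mathbb H=\ker\mathsf D\oplus d\mathfrak g\oplus I_1d\mathfrak g\oplus I_2d\mathfrak g\oplus I_3d\mathfrak g.\tag{2.3}$$

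The operator $\mathsf D^*\mathsf D-L$ is bounded. It decays on the blocks $\operatorname{Hom}(F_i,F_j)$ with $\mu_i=\mu_j$, and $L_t\to\infty$ on the other blocks. So the estimates in the proof of Lemma 2.3 show that elements of $\ker\mathsf D$ decay uniformly at a rate greater than $\delta$. Thus $\ker\mathsf D$ is finite-dimensional.

The integral of the trace of the Bogomolny expression is unchanged by deformations. Hence the implicit function theorem and the slice theorem apply as on a compact manifold. The irreducible locus of $M$ is a manifold with tangent space $\ker\mathsf D$, and it is hyperkähler by the quotient construction [HKLR].

## 3 Equivalence

### 3.1 Statement

Fix a generic $v$. For $\mathbb A\in M$, let $V^\pm_\mu$ consist of the constant sections with $\log|\sigma|\le\kappa\mu t^2+O(|t|)$ as $t\to\pm\infty$. We write $V(\mathbb A)$ for $V$ with these filtrations.

**Proposition 3.1.** *The map $\mathbb A\mapsto V(\mathbb A)$ is an injection from $M$ to the set of isomorphism classes of bifiltered bundles of type $(\mathbb F_+,\mathbb F_-)$. Every irreducible bifiltered bundle comes from an irreducible monopole.*

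The proof occupies Sections 3.2 and 3.3.

**Corollary 3.2.** *The space $M$ contains no reducible monopole if and only if all bifiltered bundles of its type are irreducible. In that case the map is bijective.*

*Proof.* Suppose that some $V$ is reducible. Taking subobjects and quotients repeatedly, we obtain at least two irreducible bifiltered bundles whose multiplicities add up to $(k_j)$. The direct sum of the corresponding monopoles is a reducible element of $M$. The other assertions follow directly from the proposition. ∎

### 3.2 The filtrations of a monopole, and uniqueness

**Lemma 3.3.** *$V(\mathbb A)$ is a bifiltered bundle. It has a presentation for which $h$ and the metric of $\mathbb F_\pm$ are mutually bounded on the respective ends.*

*Proof.* We treat the end $t\ge R$. The symmetry $(x,\phi)\mapsto(-x,-\phi)$ gives the other end. Write $\partial_{E,v}=\partial^0_v+p$, where $\partial^0$ refers to $\mathbb F_+$ and $p=O(e^{-\delta t})$.

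On $\operatorname{Hom}(F_i,F_j)$, the operator $[\partial^0_v,\cdot\,]$ is $\nabla_v-\ell_{ij}(t)$ for a real affine function $\ell_{ij}$. We call the block *decaying* if $\ell_{ij}<0$ for large $t$. Integrate from $t=R$ on the decaying blocks, and from $t=\infty$ on the others. For small $\epsilon>0$, this gives a right inverse on sections of size $O(e^{-\epsilon t})$, bounded uniformly in $R$.

For large $R$, the contraction principle then solves $[\partial_v^0,g]=-pg$ with $g=1+O(e^{-\epsilon t})$. The commutators of $\nabla_v$ with derivatives along $T$ are constant on each block. So differentiating the equation shows that $g$ is smooth and that its derivatives decay.

We now have $g^{-1}\partial_{E,v}g=\partial^0_v$ and $g^{-1}\partial_{E,\bar u}g=\partial^0_{\bar u}+\beta$. The term $\beta$ commutes with $\partial_v^0$ and tends to zero. It is therefore pulled back from $\Sigma_v$ and has only decaying blocks.

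Distinct $F_i$ and $F_j$ of equal slope have no extensions. So the slope-preserving part of $\beta$ can be removed, by induction on the difference of the constants $m$, using a unipotent gauge transformation with decaying blocks. This transformation is bounded on the end. The result is the required $\beta_+$, and (2.1) identifies the filtration. ∎

Let $g\colon V(\mathbb A)\to V(\mathbb A')$ be an isomorphism. In the presentations of Lemma 3.3, its diagonal blocks lie in $\mathfrak k_\pm\otimes\mathbb C$, and its other blocks lower the slope. Hence $|g|^2$ is bounded and subharmonic on $Y$, so $g$ is parallel. Its unitary part is an isomorphism of monopoles. This proves injectivity.

### 3.3 Construction of monopoles

Let $V$ be irreducible with presentation $P$, and let $E$ be its pull-back to $Y$. Rescale $\tau$ so that $\det\tau$ is an isomorphism of monopoles. Choose a metric $h_0$ on $E$ which equals the metric of $\mathbb F_\pm$ on the ends, and whose determinant is the metric of $\det\mathbb F_\pm$. Then $\Lambda F(h_0)$ is trace free and $O(e^{-ct^2})$.

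We use the following extension of Simpson's theorem [M1, Theorem 2.5], which applies to the cylinder $S^1\times Y$. Suppose that $\Lambda F(h_0)$ is trace free and decays in this way. Suppose also that every $S^1$-invariant saturated subsheaf $\mathcal V$ with $0<\operatorname{rank}\mathcal V<\operatorname{rank}E$ has negative analytic degree $i\int\operatorname{tr}\Lambda F(h_0|_{\mathcal V})$. Then there is an invariant metric $h=h_0b$ with $\Lambda F(h)=0$ and with $b$ and $b^{-1}$ bounded.

The invariant saturated subsheaves are the pull-backs of subbundles of $V$.

**Lemma 3.4.** *Every subbundle $V'$ other than $0$ and $V$ has analytic degree $-\infty$.*

*Proof.* Let $p=\operatorname{rank}V'$. Choose an elementary monopole $N$ whose line bundle is $\det V'$. Let $\psi\colon N\to\bigwedge^pE$ be the inclusion, and set $f:=\log|\psi|$. The analytic degree is a negative multiple of $\int_Y\Delta f$. By the Chern–Weil formula, $\Delta f$ is the sum of a non-negative function and an integrable one. So a finite degree forces $\bar f=O(|t|)$.

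Fix an end, and let $r'_\mu$ be the rank of $\operatorname{Gr}_\mu V'$ there. The component of $\psi$ in $\bigotimes_\mu\bigwedge^{r'_\mu}\operatorname{Gr}_\mu V$ is holomorphic and non-zero. Hence (2.1) gives
$$\bar f(t)\ge\kappa\Bigl(\sum_\mu\mu r'_\mu-\deg V'\Bigr)t^2-O(|t|).$$
Each $\operatorname{Gr}_\mu V$ is polystable of slope $\mu$. So the bracket is non-negative, and it vanishes only if all $\operatorname{Gr}_\mu V'$ are direct summands. A finite degree would thus make $V'$ a subobject. ∎

We obtain a monopole with metric $h=h_0b$.

**Lemma 3.5.** *On each end, $b$ converges to an element of $\mathfrak k_\pm\otimes\mathbb C$, with all derivatives, at every exponential rate less than $\delta_0$.*

*Proof.* The interior estimates for Hermitian–Einstein metrics ([BS], [JW, Theorem C.1]) bound all derivatives of $b$. On the end $t\gg0$, with the operators of $\mathbb F_+$, we have [Si, Lemma 3.1]
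$$Lb=O\bigl(|db|^2+e^{-ct^2}\bigr),\qquad \Delta\operatorname{tr}b\ge c|db|^2-O(e^{-ct^2}).$$
Set $\mathsf e(t):=\int_{\{t\}\times T}|db|^2$. Since $\operatorname{tr}b$ is bounded, the second inequality gives $\int^\infty t\,\mathsf e(t)\,dt<\infty$. In particular, $db\to0$ uniformly.

Write $b=b^0(t)+b^\perp$ with $b^0\in\mathfrak k_+\otimes\mathbb C$. The gap $\delta_0$ gives $b^\perp\to0$. We also have $(b^0)''=O(\mathsf e+e^{-ct^2})$, so $(b^0)'$ is integrable. Thus $b$ converges uniformly.

Pair the first equation with $b-b^0(R)$ on $\{t\ge R\}$. This factor is $o(1)$ as $R\to\infty$, and the boundary term is at most $\mathsf e(R)/2\delta_0$. We get
$$(1-o(1))\int_R^\infty\mathsf e\le\frac{\mathsf e(R)}{2\delta_0}+O(e^{-cR^2}).$$
Hence $\int_R^\infty\mathsf e=O(e^{-2\delta'R})$ for every $\delta'<\delta_0$. Elliptic estimates give the decay of the higher derivatives. ∎

The limit of $b^{1/2}$ commutes with the operators of $\mathbb F_\pm$, so the monopole lies in $M$. Its bifiltered bundle is $V$, because $b^{\pm1}$ are bounded. It is irreducible, since a direct summand would give a subobject. This proves Proposition 3.1. ∎

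### 3.4 Dependence on parameters

From now on, we assume that $M$ contains no reducible monopole.

**Proposition 3.6.** *The point of $M$ attached to a presentation depends continuously on the presentation in the $C^\infty$ topology. A holomorphic family of presentations gives a holomorphic map to $(M,I_v)$. Up to a universal sign, the pull-back of $\Omega_v$ on tangent vectors $\partial_1,\partial_2$ is*
$$\int_{\Sigma_v}\operatorname{tr}\bigl(\tau^{-1}\partial_1\tau\;\partial_2\beta_+-\partial_1\beta_-\;\partial_2\tau\;\tau^{-1}\bigr)\wedge du.\tag{3.1}$$

*Proof.* Let $\mathbb A$ correspond to $P_0=(\tau_0,\beta^0_\pm)$. For $P$ near $P_0$, set $q:=1+\chi_+(\tau\tau_0^{-1}-1)$, and consider the mini-holomorphic structure
$$q^{-1}(\bar\partial+\beta_-)q$$
on the bundle of $\mathbb A$. On the negative end it is $\bar\partial+\beta_-$. On the positive end it is $\tau_0(\bar\partial+\beta_+)\tau_0^{-1}$. With the metric of $\mathbb A$, it therefore defines a deformation $a(P)\in H^l_\delta\otimes\mathbb H$. This deformation is continuous and holomorphic in $P$, and it solves the complex part of the Bogomolny equation.

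By Lemma 2.3 and the implicit function theorem, there is $\eta\in\mathfrak g/\mathbb Ri$, depending smoothly on $a(P)$, such that the complex gauge transformation $e^{i\eta}$ solves the remaining equation. The result is the monopole attached to $P$. This proves continuity.

The derivative of $a$ at $P_0$ lies in $\ker\mathsf D\oplus d\mathfrak g\oplus I_vd\mathfrak g$. The derivative of the map to $M$ is its projection to $\ker\mathsf D$. By (2.3), this projection is complex linear and preserves $\Omega_v$. Finally,
$$\partial_ia=\partial_i\beta_-+\bar\partial_E(\chi_+\,\partial_i\tau\,\tau^{-1}).$$
Substituting in (2.2) and applying Stokes' theorem gives (3.1). ∎

## 4 Completeness and curvature

### 4.1 Completeness

Set $\mathcal N(\mathbb A):=\|\phi\|_{L^2(\{|t|\le1\})}$. This function is 1-Lipschitz on $M$. So completeness follows from the next proposition.

**Proposition 4.1.** *The function $\mathcal N$ is proper.*

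*Proof.* Let $\mathbb A_n$ be a sequence on which $\mathcal N$ is bounded, and fix a generic $v$. Constants below are independent of $n$. We argue on the end $t\ge0$; the other end is symmetric. List the slopes of $\mathbb F_+$ in increasing order, each $\mu_j$ repeated $k_jr_j$ times, and let $s_p$ be the sum of the first $p$ of them.

*Step 1: a local limit.* Since $\nabla^*\nabla\phi=0$, we have $\Delta|\phi|^2=2|\nabla\phi|^2$. So $|\phi_n|\le C$ on $\{t=0\}$. The sum $\lambda_p$ of the $p$ smallest eigenvalues of $i\phi_n$ is superharmonic, and $\lambda_p-2\pi s_pt/|T|$ is bounded for $t\ge0$. The minimum principle gives
$$\lambda_p\ge2\pi s_pt/|T|-C.\tag{4.1}$$
The same argument for the largest eigenvalue gives $|\phi_n|\le C(1+|t|)$.

The curvatures are therefore locally bounded in $L^2$. In dimension three, Uhlenbeck's theorem and elliptic regularity give a subsequence that converges smoothly on compact sets, modulo gauge. Let $\mathbb A_\infty$ be the limit, and let $V_\infty$ be its bundle on $\Sigma_v$.

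*Step 2: the filtrations converge.* Let $\mu$ be one of the slopes, and let $p$ be the rank of $V^+_{n,\mu}$. The determinant of this subbundle is the line bundle of the fixed monopole $N=\bigotimes_{\mu_j\le\mu}(\det F_j)^{k_j}$, where $j\in J_+$. By Lemma 3.3, the inclusion $\psi_n\colon N\to\bigwedge^pE_n$ is bounded for $t\ge0$.

Normalize it by $\max_{t=0}|\psi_n|=1$. Then $|\psi_n|\le1$ for $t\ge0$. A subsequence converges to a mini-holomorphic section $\psi_\infty\ne0$ with the same bound.

If $\psi_\infty$ had a zero, it would vanish along a whole line. The mean of $\log|\psi_\infty|$ would then have second derivative at least some $c>0$, which contradicts the bound. So $\psi_\infty$ has no zero, and $V^+_{n,\mu}$ converges smoothly to a subbundle $V^+_{\infty,\mu}$.

*Step 3: the graded pieces are semistable.* Let $R_t$ be the scattering map of $\mathbb A_\infty$ along a line, from level $0$ to level $t$. By (4.1), $R_t$ expands every vector of $\bigwedge^{p-1}E$ by at least $\exp(\kappa s_{p-1}t^2-Ct)$. By Step 2, its determinant on $V^+_{\infty,\mu}$ is at most $C\exp(\kappa s_pt^2+Ct)$ in absolute value. Comparing singular values, we get
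$$\bigl\|R_t|_{V^+_{\infty,\mu}}\bigr\|\le C\exp(\kappa\mu t^2+Ct).$$

Let $V'$ be a subbundle of rank $p'$ lying between two consecutive steps of the filtration. By these bounds, $\det V'$ grows at most like $\exp(\kappa s_{p'}t^2+Ct)$. Define $f$ for $V'$ as in Lemma 3.4. Then
$$\bar f\le\kappa(s_{p'}-\deg V')t^2+Ct+C.$$
Since $\bar f$ is convex, $\deg V'\le s_{p'}$. Thus $\operatorname{Gr}^+_\mu V_\infty$ is semistable of slope $\mu$.

*Step 4: conclusion.* By semicontinuity, $\dim\operatorname{Hom}(F_j,\operatorname{Gr}^+_\mu V_\infty)\ge k_j$ when $\mu_j=\mu$. The $F_j$ are non-isomorphic stable bundles, so the evaluation map
$$\bigoplus_{\mu_j=\mu}F_j\otimes\operatorname{Hom}(F_j,\operatorname{Gr}^+_\mu V_\infty)\to\operatorname{Gr}^+_\mu V_\infty$$
is injective. By comparing ranks, it is an isomorphism, and the dimensions equal $k_j$.

Since these dimensions do not jump, the isomorphisms of the graded pieces with the sums of the $F_j$ can be chosen to converge. Hence $V_\infty$ is bifiltered of the given type, and suitable presentations of $V(\mathbb A_n)$ converge to a presentation of it. By Corollary 3.2 and Proposition 3.6, the subsequence converges in $M$. ∎

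### 4.2 The spectral map

Let $w$ be a unit vector parallel to a vector of $\Gamma$. The lines in the direction $w$ close up in $Y$. They are parametrized by $z\in\mathbb C^*$, with $\log|z|$ proportional to $t$. Let $g(z)$ be the monodromy of $\nabla_w-i\phi$. Its characteristic polynomial defines the spectral curve of [CW].

The functions $\operatorname{tr}\bigwedge^pg(z)$ are holomorphic in $z$. Since $|\phi|\le C|t|+O(1)$ with $C$ depending only on the type, they are Laurent polynomials of bounded degree. Their coefficients define a map $\mathfrak h\colon M\to\mathbb C^N$.

**Proposition 4.2.** *The map $\mathfrak h$ is $I_w$-holomorphic and proper, and its components Poisson commute.*

*Proof.* Each component has the form $H=\int\rho(z)\operatorname{tr}\bigwedge^pg(z)$ with $\rho$ smooth and compactly supported. This formula defines a gauge invariant holomorphic function on all pairs $(\nabla,\phi)$, and it involves only $\nabla_w-i\phi$.

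By (2.2), its Hamiltonian vector field $a_H$ is compactly supported and has only a $d\bar u_w$-component. So $\Omega_w(a_H,a_{H'})=0$. Gauge invariance places $a_H$ in $\ker\mathsf D\oplus d\mathfrak g\oplus I_wd\mathfrak g$. Its projection to $\ker\mathsf D$ is the Hamiltonian vector field on $M$, and the projection preserves $\Omega_w$. Hence $\{H,H'\}=0$.

To prove properness, let $m$ be the mean of $|\phi|$ on $\{t=0\}$, and set
$$\varrho:=(m^2+|\phi|^2)^{1/2},\qquad U:=i\phi/\varrho.$$
The functions $|\phi|$ and $\varrho$ are subharmonic. The total masses of their Laplacians are determined by the asymptotic slopes, so they are independent of $\mathbb A$ and $m$.

The mean-zero part of the Green function of $Y$ is square integrable. Hence $\bigl\||\phi|-m\bigr\|_{L^2(\{|t|\le1\})}\le C$. By Proposition 4.1, $m\to\infty$ along any divergent sequence in $M$. Since $(\phi,m)$ is a harmonic section, we also have $\Delta\varrho\ge\varrho|\nabla U|^2$, and so $\int_Y|\nabla U|^2\le C/m$.

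There is therefore a closed line in $\{|t|\le1\}$ on which
$$\int|\nabla U|^2\le C/m,\qquad\int(|\phi|-m)^2\le C.$$
The function $\operatorname{tr}\phi$ is fixed by the type, so $\operatorname{tr}U=O(1/m)$ on this line. For large $m$, the largest eigenvalue of $U$ is thus at least $3\epsilon$ at some point of the line, where $\epsilon>0$ depends only on the rank. The eigenvalues vary by $O(m^{-1/2})$ along the line. So some interval $[y-\eta,y+\eta]\subset[\epsilon,2\epsilon]$ contains none of them anywhere on the line, with $\eta>0$ depending only on the rank.

Solve $\nabla_w\sigma=\varrho U\sigma$, starting from a top eigenvector, and set $Q:=\langle U\sigma,\sigma\rangle/|\sigma|^2$. Then
$$Q'\ge-|\nabla U|+2\varrho\,\frac{|(U-Q)\sigma|^2}{|\sigma|^2}.$$
When $|Q-y|\le\eta/2$, the last term is at least $m\eta^2/2$. The integral of $|\nabla U|$ over an interval of length $s$ is at most $Cm^{-1/2}(1+s)$. So for large $m$, the function $Q$ cannot descend from $y+\eta/2$ to $y-\eta/2$.

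Hence $Q\ge\epsilon$ for all positive times, and $(\log|\sigma|)'=\varrho Q\ge\epsilon m$. The spectral radius of $g(z)$ is then at least $e^{cm}$ for some $z$ in a fixed compact set. Thus $\mathfrak h$ tends to infinity. ∎

This completes the proof of Theorem 1.1.

### 4.3 The four-dimensional case

**Proposition 4.3.** *Suppose that $M$ is connected, non-compact and of real dimension four, with finite Betti numbers and $b_1(M)=0$. Then its curvature is square integrable.*

*Proof.* On a symplectic surface, commuting functions have linearly dependent differentials. So the Stein factorization of $\mathfrak h$ is a proper map $\pi\colon M\to Z$, with connected fibres, onto an open Riemann surface. We have $b_1(Z)=0$. The surface $Z$ is not a disc, because $M$ is complete and Ricci-flat and so has no non-constant bounded harmonic function [CY]. Hence $Z=\mathbb C$.

The canonical bundle of $M$ is trivial. So $\pi$ is a relatively minimal elliptic fibration without multiple fibres, and each singular fibre has positive Euler number. The preimage of a large disc is bounded by a torus bundle over a circle. By the Mayer–Vietoris sequence, its Betti numbers are bounded independently of the disc. There are thus only finitely many singular fibres.

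Outside a compact set, $\rho:=\log|\pi|$ is positive and pluriharmonic, and $s:=d\pi/\pi$ has no zero. The form $s$ gives an exact sequence $0\to\mathcal O\to\Omega^1_M\to\mathcal O\to0$. Let $\beta$ be its second fundamental form, and set $f:=\log|s|^2$. The two line bundles have curvatures $\mp\partial\bar\partial f$. The Bott–Chern formula [BC] for the curvature $\Theta$ of $\Omega_M^1$ reads
$$\det\Theta=\partial\bar\partial\gamma,\qquad\gamma=\partial f\wedge\bar\partial f+\beta\wedge\beta^*.$$
Here $|\gamma|\le C|\nabla s|^2/|s|^2$, and $\det\Theta$ is a non-zero constant multiple of $|\mathrm{Rm}|^2\,\mathrm{dvol}$.

Let $\chi=\chi(\rho/R)$ be a cut-off function equal to $1$ for $\rho\le2R$ and to $0$ for $\rho\ge3R$. Since $\rho$ is pluriharmonic, $|\partial\bar\partial\chi|\le CR^{-2}|s|^2$. Stokes' theorem gives
$$\int\chi\,|\mathrm{Rm}|^2\le C+CR^{-2}\int_{2R\le\rho\le3R}|\nabla s|^2.$$
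By Bochner's formula, $\Delta|s|^2=2|\nabla s|^2$. Integrating this against another cut-off function of $\rho/R$, we obtain
$$\int_{2R\le\rho\le3R}|\nabla s|^2\le CR^{-2}\int_{R\le\rho\le4R}|\nabla\rho|^4.$$
Since $M$ is complete, the gradient estimate of [CY] on unit balls gives $|\nabla\rho|\le C\rho$. The flux of $\nabla\rho$ through its level sets is constant, so $\int_{R\le\rho\le4R}|\nabla\rho|^2=CR$. Altogether,
$$\int\chi\,|\mathrm{Rm}|^2\le C+C/R.$$
We let $R\to\infty$. ∎

## 5 Del Pezzo surfaces

Let $S$ be a del Pezzo surface with canonical class $K$, and let $\Sigma\in|-K|$ be smooth. Degrees and slopes of bundles on $S$ are those of their restrictions to $\Sigma$.

### 5.1 Resolutions of points

We use a full exceptional collection $(\{\mathcal A_i\};\mathcal B',\mathcal B'';\mathcal C)$ of vector bundles on $S$. In the table, $S_n$ is the blow-up of $\mathbb P^2$ at $n$ points. It has hyperplane class $H$ and exceptional curves $e_1,\dots,e_n$, and $\mathcal T^\vee$ is the pull-back of the cotangent bundle of $\mathbb P^2$.

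| $S$ | $\mathcal A_i$ | $\mathcal B',\ \mathcal B''$ | $\mathcal C$ | slopes |
|---|---|---|---|---|
| $\mathbb P^2$ | $\mathcal O(-2)$ | $\mathcal O(-1)$ only | $\mathcal O$ | $-6;\ -3;\ 0$ |
| $\mathbb P^1\times\mathbb P^1$ | $\mathcal O(-1,-1)$ | $\mathcal O(-1,0),\ \mathcal O(0,-1)$ | $\mathcal O$ | $-4;\ -2,-2;\ 0$ |
| $S_1$ | $\mathcal O$ | $\mathcal O(H-e_1),\ \mathcal O(e_1)$ | $\mathcal O(H)$ | $0;\ 2,1;\ 3$ |
| $S_2$ | $\mathcal O(-e_i)$ | $\mathcal O,\ \mathcal T^\vee(-H-K)$ | $\mathcal O(-2H-K)$ | $-1;\ 0,-\frac12;\ 1$ |
| $S_3,\dots,S_6$ | $\mathcal O(-e_i)$ | $\mathcal O,\ \mathcal O(-2H-K)$ | $\mathcal O(-H-K)$ | $-1;\ 0,3-n;\ 6-n$ |
| $S_7,S_8$ | $\mathcal O(-e_i)$ | $\mathcal O,\ \mathcal O(-H-K)$ | $\mathcal T^\vee(H-K)$ | $-1;\ 0,6-n;\ \frac{15}2-n$ |

The first three rows are the standard collections on $\mathbb P^2$ and on $\mathbb P^1$-bundles over $\mathbb P^1$. For the other rows, start from a full exceptional collection $(\mathcal E_1,\mathcal E_2,\mathcal O)$ on $\mathbb P^2$, where $(\mathcal E_1,\mathcal E_2)$ is $(\mathcal O(-2),\mathcal O(-1))$ or one of its two mutations. By Orlov's theorem [Or], $(\mathcal E_1,\mathcal E_2,\{\mathcal O(-e_i)\},\mathcal O)$ is a full exceptional collection on $S_n$. By Serre duality, so is $(\{\mathcal O(-e_i)\},\mathcal O,\mathcal E_1(-K),\mathcal E_2(-K))$.

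In every row, the $\mathcal A_i$ are mutually orthogonal line bundles of the same degree, and
$$\mu(\mathcal A_i)<\mu(\mathcal C),\qquad\mu(\mathcal B'')\le\mu(\mathcal B').\tag{5.1}$$

If $\mathcal E$ precedes $\mathcal E'$ in the collection, then $R\operatorname{Hom}(\mathcal E,\mathcal E'(K))=0$ by Serre duality. Hence
$$R\operatorname{Hom}_S(\mathcal E,\mathcal E')\simeq R\operatorname{Hom}_\Sigma(\mathcal E|_\Sigma,\mathcal E'|_\Sigma).\tag{5.2}$$
Similarly, each $\mathcal E|_\Sigma$ is simple, and therefore stable. The restrictions are pairwise non-isomorphic. Indeed, an isomorphism would lift by (5.2) to a map whose determinant has no zero on the ample curve $\Sigma$, and this map would be an isomorphism on $S$. Together with (5.1), these facts give $\operatorname{Hom}_S(\mathcal B',\mathcal B'')=0$.

**Lemma 5.1.** *For each $x\in S$, there are exact sequences*
$$0\to\bigoplus_i\mathcal A_i\to\mathcal V_x\to\mathcal C^{\oplus\operatorname{rank}\mathcal C}\to\mathcal O_x\to0,\qquad 0\to\mathcal B''^{\oplus k''}\to\mathcal V_x\to\mathcal B'^{\oplus k'}\to0.$$
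*They are unique up to isomorphism, and $k',k''$ depend only on the deformation type of $S$.*

*Proof.* Let $\mathcal K$ be the kernel of $\mathcal C\otimes\operatorname{Hom}(\mathcal C,\mathcal O_x)\to\mathcal O_x$. It lies in the subcategory generated by the $\mathcal A_i$, $\mathcal B'$ and $\mathcal B''$. We have
$$R\operatorname{Hom}(\mathcal K,\mathcal A_i)=R\operatorname{Hom}(\mathcal O_x,\mathcal A_i)[1]=\mathbb C[-1].$$
So the component of $\mathcal K$ in $\langle\mathcal B',\mathcal B''\rangle$ is a sheaf $\mathcal V_x$, which is an extension of $\mathcal K$ by $\bigoplus\mathcal A_i$.

There is a triangle $\mathcal B''\otimes W''\to\mathcal V_x\to\mathcal B'\otimes W'$ with graded vector spaces $W'$ and $W''$. The connecting maps on cohomology sheaves vanish, because $\operatorname{Hom}(\mathcal B',\mathcal B'')=0$. So $W'$ and $W''$ are concentrated in degree zero.

Any sequences of the stated form give the semiorthogonal decomposition of $\mathcal O_x$, so they are unique. The multiplicities are determined by the class of $\mathcal O_x$ in $K_0(S)$. ∎

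The rank of $\mathcal V_x$ is $2$ in the first three rows, $n+1$ for $2\le n\le6$, and $n+4$ for $n=7,8$.

### 5.2 Points as bifiltered bundles

Let $J_+$ index the $\mathcal A_i$ and $\mathcal C$, and let $J_-$ index $\mathcal B'$ and $\mathcal B''$. Let $F_j$ be their restrictions to $\Sigma$, with the multiplicities of Lemma 5.1. For $x\notin\Sigma$, the two sequences and (5.1) make $V_x:=\mathcal V_x|_\Sigma$ a bifiltered bundle. If $\mathcal B'$ and $\mathcal B''$ have equal slopes, the second sequence splits uniquely on $\Sigma$.

**Proposition 5.2.** *The map $x\mapsto V_x$ is a bijection from $S\setminus\Sigma$ to the isomorphism classes of bifiltered bundles with these graded pieces. All of them are irreducible. Locally in the Zariski topology of $S\setminus\Sigma$, there are presentations such that $\tau^{\pm1}$ and $\beta_\pm$ are finite sums of regular functions of $x$ times smooth tensors on $\Sigma$.*

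*Proof.* Let $V$ be a non-zero bifiltered bundle built from the $F_j$ with arbitrary multiplicities. By (5.2), its negative filtration lifts to an extension $\mathcal V$ of copies of $\mathcal B'$ by copies of $\mathcal B''$. Its positive filtration lifts to a complex
$$\mathcal A\to\mathcal V\to\mathcal C^{\oplus k},$$
where $\mathcal A$ is a sum of copies of the $\mathcal A_i$. Isomorphisms of bifiltered bundles lift as well.

The complex is exact near the ample curve $\Sigma$, hence outside a finite set. Its terms are locally free on a smooth surface, so its only cohomology is the cokernel $Q$ of the last map. The length of $Q$ is a linear function of the multiplicities. It is positive, because the members of the collection are independent in $K_0(S)$.

For the multiplicities of Lemma 5.1, the length is one. So $Q=\mathcal O_x$ for some $x\notin\Sigma$, and the uniqueness in Lemma 5.1 gives $V\simeq V_x$. This construction is inverse to $x\mapsto V_x$. A non-trivial subobject and its quotient would give two positive lengths with sum one. Hence $V_x$ is irreducible.

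Applying the construction of Lemma 5.1 to the diagonal of $S\times S$ makes $V_x$ an algebraic family. Over a small affine open set $\mathcal U\subset S\setminus\Sigma$, we trivialize the multiplicity bundles. Cover $\Sigma$ by two affine open sets $\Sigma^1,\Sigma^2$. The filtrations split algebraically over each $\mathcal U\times\Sigma^i$. Gluing these splittings with a partition of unity on $\Sigma$ gives the required presentations. ∎

**Corollary 5.3.** *Suppose that $v$ is generic for a type $(\mathbb F_+,\mathbb F_-)$, that $\Sigma_v\simeq\Sigma$, and that the bundles and multiplicities of the type are those above. Then $M$ contains no reducible monopole. There is a biholomorphism $S\setminus\Sigma\to(M,I_v)$, and it pulls $\Omega_v$ back to a rational form on $S$ with a simple pole along $\Sigma$.*

*Proof.* Corollary 3.2 and Propositions 3.6 and 5.2 give a holomorphic bijection, which is therefore a biholomorphism. By (3.1), the pull-back of $\Omega_v$ is a regular algebraic form, and it has no zero. Its ratio to a form with a simple pole along $\Sigma$ is a unit on $S\setminus\Sigma$. The divisor of this unit is a multiple of the ample curve $\Sigma$, so the unit is constant. ∎

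## 6 Proof of Theorem 1.2

### 6.1 Results on gravitational instantons

We use three theorems.

1. A non-flat gravitational instanton has one of the six types of Section 1.2 [SZ, Theorem 1.2]. Its cross-section at infinity has first Betti number two only for the type ALH\*. For the ends that occur in the types ALG and ALG\*, see [CC, CV].
2. After a hyperkähler rotation, an ALH\* gravitational instanton $(X,I_1)$ is the complement of a smooth anticanonical curve $\Sigma_0$ in a weak del Pezzo surface $S_0$. The form $\omega_2+i\omega_3$ has a simple pole along $\Sigma_0$ [HSVZ, Theorems 1.2 and 1.4].
3. If a diffeomorphism between two ALH\* gravitational instantons matches the cohomology classes of their hyperkähler triples, then some diffeomorphism matches the triples themselves [CJL].

### 6.2 The type attached to $X$

Take $X=S_0\setminus\Sigma_0$ as in (2), and let $v_0$ be the first basis vector of $\mathbb R^3$. Let $\Pi\colon H_2(X,\mathbb Z)\to\mathbb R^3$ be the period map of $(\omega_1,\omega_2,\omega_3)$. There is an exact sequence
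$$0\to H_1(\Sigma_0,\mathbb Z)\to H_2(X,\mathbb Z)\to\Sigma_0^\perp\to0,\qquad\Sigma_0^\perp\subset\operatorname{Pic}S_0,$$
in which the first map sends a loop to the tube over it. We write $D_\gamma$ for the image of $\gamma$ in $\Sigma_0^\perp$.

Let $\Gamma$ be the image of the tube classes under $\Pi$. Then $u_{v_0}(\Gamma)$ is the period lattice of $2\pi i\operatorname{Res}(\omega_2+i\omega_3)$. So $\Gamma$ is a lattice of rank 2 transverse to $v_0$. We choose $t$ with $t(v_0)>0$.

We recall the residue formula for periods [Lo, LL], which holds for any such pair and any form $\Omega$ with a simple pole. Identify the curve with $\mathbb C$ modulo the tube periods by integrating $\pm2\pi i\operatorname{Res}\Omega$, with a suitable universal sign. Then $\int_\gamma\Omega$ is congruent to the Abel sum of the restriction of $D_\gamma$. In particular, $\Sigma_0=\Sigma_{v_0}$.

Since $\operatorname{Pic}S_0/\Sigma_0^\perp\simeq\mathbb Z$, we can choose a homomorphism $\xi\colon\operatorname{Pic}S_0\to Y$ with the following properties:

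- $\xi(D_\gamma)\equiv\Pi(\gamma)\pmod\Gamma$ for every $\gamma$;
- $u_{v_0}\xi(D)$ is the Abel sum of $D|_{\Sigma_0}$ for every $D$.

**Lemma 6.1.** *For $v$ near $v_0$, there is a smooth family of anticanonical pairs $(S_v,\Sigma_v)$ deforming $(S_0,\Sigma_0)$, such that $D|_{\Sigma_v}$ has Abel sum $u_v\xi(D)$. It carries forms $\Omega^0_v$ with simple poles along $\Sigma_v$, whose periods are $u_v\circ\Pi$ under the diffeomorphisms $X\simeq S_v\setminus\Sigma_v$ given by the family.*

*Proof.* Suppose first that $S_0$ is an iterated blow-up of $\mathbb P^2$. Then the pair is built from its curve, a line bundle of degree three and $n$ points of the curve. Otherwise $S_0$ is $\mathbb P^1\times\mathbb P^1$ or the second Hirzebruch surface. Then the pair is built from its curve and two line bundles $L_1,L_2$ of degree two, as the projectivization of the direct image of $L_2$ under the double cover defined by $L_1$.

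Both constructions work in families. We apply them to $\Sigma_v$, with the bundles and points prescribed by $u_v\xi$. Normalize $\Omega_v^0$ by its residue as above. Its periods are congruent to $u_v\circ\Pi$ modulo $u_v(\Gamma)$. They are continuous in $v$ and equal to $u_v\circ\Pi$ at $v_0$, so they are equal to it throughout. ∎

Call $v$ *admissible* if it is near $v_0$ and $u_v$ is injective on the preimage of $\xi(\operatorname{Pic}S_0)$ in $\mathbb R^3$. This excludes only countably many directions near $v_0$.

**Lemma 6.2.** *For admissible $v$, the surface $S_v$ is a del Pezzo surface.*

*Proof.* Otherwise $S_v$ contains a $(-2)$-curve disjoint from $\Sigma_v$. Its class $\gamma\in H_2(X,\mathbb Z)$ satisfies $u_v\Pi(\gamma)=0$, so $\Pi(\gamma)=0$. On $S_0$, the class $D=D_\gamma$ then has $D^2=-2$ and trivial restriction to $\Sigma_0$.

We claim that $D$ or $-D$ is effective. If $H^0(-D)=0$, then $H^2(D-\Sigma_0)=0$ and $H^2(D)=0$ by Serre duality. So $H^1(D)$ surjects onto $H^1(\mathcal O_{\Sigma_0})$. Since $\chi(D)=0$, we get $H^0(D)\ne0$.

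The resulting effective divisor is disjoint from $\Sigma_0$. It is therefore a holomorphic cycle $\gamma'$ in $X$. The class $\gamma\mp\gamma'$ is a tube class on which $\omega_2+i\omega_3$ has period zero, so it vanishes. Then $\int_{\gamma'}\omega_1>0$ contradicts $\Pi(\gamma)=0$. ∎

Let $\mathcal E_j$ be the members of the collection of Section 5.1 on $S_v$. Their ranks and Chern classes do not depend on $v$. Let $F_j$ be the elementary monopole with data
$$\bigl(\operatorname{rank}\mathcal E_j,\ \deg\mathcal E_j,\ \xi(c_1(\mathcal E_j))\bigr),$$
and take the multiplicities of Lemma 5.1. Since $\mathcal O_x$ has rank zero and $c_1=0$, this defines a type, of rank at most $12$.

Every admissible $v$ is generic for this type. By Lemma 2.1 and [At], the bundle of $F_j$ on $\Sigma_v$ is $\mathcal E_j|_{\Sigma_v}$. So Corollary 5.3 applies to one and the same moduli space for all admissible $v$.

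### 6.3 Comparison of periods

For real $\lambda\ne0$, let $M_\lambda$ be the moduli space obtained from $\lambda\Gamma$ and $\lambda\xi$ in place of $\Gamma$ and $\xi$. Let $\Pi_\lambda$ be its period map. Multiplication by $\lambda$ identifies the corresponding elliptic curves and bifiltered bundles, and it multiplies (3.1) by $\lambda$.

By Corollary 5.3 and Lemma 6.1, for every admissible $v$ we obtain diffeomorphisms $f_{v,\lambda}\colon X\to M_\lambda$ and a constant $c_v\in\mathbb C^*$, independent of $\lambda$, such that
$$u_v\circ\Pi_\lambda\circ(f_{v,\lambda})_*=\lambda c_v\;u_v\circ\Pi.\tag{6.1}$$

**Lemma 6.3.** *For some $\lambda$, there is a diffeomorphism $f\colon X\to M_\lambda$ with $\Pi_\lambda\circ f_*=\Pi$.*

*Proof.* There are only countably many homomorphisms $H_2(X,\mathbb Z)\to H_2(M_1,\mathbb Z)$. So $(f_{v,1})_*$ is constant on an uncountable set $\mathcal S$ of admissible directions.

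Let $p_1,p_2$ be a basis of $\Gamma$, and let $q_1,q_2$ be the values of $\Pi_1\circ(f_{v,1})_*$ on the corresponding tube classes. By (6.1),
$$u_v(q_1)\,u_v(p_2)=u_v(q_2)\,u_v(p_1)\qquad(v\in\mathcal S).$$
The $u_v$ give infinitely many points on the conic of null covectors. Hence the symmetric tensor $q_1p_2-q_2p_1$ is a multiple of the Euclidean metric. It vanishes on the covector $t$, so it is zero. By unique factorization, $q_i=cp_i$ for a real number $c$. Thus $c_v=c\ne0$ for all $v\in\mathcal S$.

Take $\lambda=1/c$. By countability again, two different directions $v\in\mathcal S$ give the same map $(f_{v,\lambda})_*=:f_*$. By (6.1), $\Pi_\lambda\circ f_*-\Pi$ takes values in the kernels of both functions $u_v$. It therefore vanishes. ∎

### 6.4 End of the proof

The space $M_\lambda$ contains no reducible monopole, so it is complete by Theorem 1.1. It is diffeomorphic to $X$. Hence it is connected and non-compact, its Betti numbers are finite, and $b_1=0$. By Proposition 4.3, it is a gravitational instanton.

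Its cross-section at infinity is a circle bundle of non-zero degree over a torus. So it is not flat, and it has type ALH\* by (1). By Lemma 6.3 and (3), it is isomorphic to $X$ as a hyperkähler manifold. This proves Theorem 1.2. ∎
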